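\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lie}{\mathcal L}

\begin{document}

\title[The Weyl problem for Ricci-flat metrics]{The Weyl problem for Ricci-flat
metrics and the Brown--York mass near $(n-1)$-convex Euclidean domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\R^{n+1}$ be a compact domain whose boundary $\Sigma$ is strictly
$(n-1)$-convex, that is, has positive definite Brown--York tensor. Under this
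condition, the Dirichlet problem for Ricci-flat metrics was known to be well
posed up to a finite dimensional indeterminacy. We show that there is no
indeterminacy: every metric on $\Sigma$ close to the induced one is the boundary
metric of a Ricci-flat metric close to the Euclidean one, unique up to
diffeomorphism. The domain need not be convex, star-shaped or simply connected.
We also prove that the Shi--Tam inequality
$$\int_\Sigma H\le\int_\Sigma H_0$$
holds for all metrics of non-negative scalar curvature on $M$ which are
$C^1$-close to the Euclidean metric and induce the same metric on $\Sigma$. This
local statement fails as soon as the Brown--York tensor has a negative
eigenvalue, and for $n\ge3$ it cannot be made global.
\end{abstract}


\maketitle

\section{Introduction}

The Weyl problem for Ricci-flat metrics, also called the Dirichlet problem, asks
for a Ricci-flat metric on a compact $(n+1)$-dimensional manifold inducing a
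given metric $\gamma$ on the boundary $\Sigma$. Because of the Gauss equation, it
is not an elliptic problem \cite{A1}. Its behaviour is governed by the
\emph{Brown--York tensor} $T=H\gamma-A$, where $A$ is the second fundamental form
of $\Sigma$ and $H=\tr A$. The following result is due to Anderson and Witten
(see \cite{W} and \cite[Section 1]{AA}).

\begin{theorem}\label{fredholm}
At a Ricci-flat metric whose Brown--York tensor is definite, the linearized
Dirichlet problem for smooth metrics, taken modulo diffeomorphisms fixing the
boundary, has finite dimensional kernel and cokernel.
\end{theorem}

The kernel may be non-trivial, even for convex boundaries: this happens for the
Riemannian Schwarzschild metric cut at the photon radius \cite[Remark 4.5]{A2}.
For $n=2$, a Euclidean domain has $T>0$ exactly when it is strictly convex. The
vanishing of the kernel is then the classical infinitesimal rigidity of ovaloids,
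and local solvability is the openness step in Weyl's embedding problem
\cite{Ni}. For $n\ge3$, Schlenker \cite{Sc} treated convex umbilical boundaries.
But in these dimensions the condition $T>0$ is much weaker than convexity, and to
our knowledge it was not known whether it suffices for a Euclidean domain.

Throughout, $n\ge2$ and $M\subset\R^{n+1}$ is a compact connected domain with
smooth boundary $\Sigma$. We write $g_0$ for the Euclidean metric, $\gamma$ for
the induced metric on $\Sigma$, $\nu_0$ for the outward unit normal, and
$A_0=d\nu_0$, $H_0=\tr A_0$, $T_0=H_0\gamma-A_0$. The smallest eigenvalue $\tau$
of $T_0$ is the sum of the $n-1$ smallest principal curvatures, and $M$ is called
\emph{strictly $(n-1)$-convex} if $\tau>0$ everywhere. For another metric $g$ on
$M$, the corresponding objects are $\nu$, $A$, $H$, $T$, and $R$ is the scalar
curvature. Metrics are smooth up to the boundary unless otherwise stated. We call
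$g$ \emph{trivial} if $g=F^*g_0$ for a diffeomorphism $F$ of $M$ fixing $\Sigma$
pointwise. Our main results are the three theorems below.

\begin{theorem}\label{weyl}
Let $M$ be strictly $(n-1)$-convex and let $0<\alpha<1$.
\begin{enumerate}
\item[(a)] If a smooth symmetric tensor $h$ solves the linearized equation
$\Ric'_{g_0}(h)=0$ and vanishes on $T\Sigma$, then $h=\Lie_Yg_0$ for a vector
field $Y$ vanishing on $\Sigma$.
\item[(b)] Every Ricci-flat metric which induces $\gamma$ and is sufficiently
$C^1$-close to $g_0$ is trivial.
\item[(c)] There are a $C^{4,\alpha}$-neighbourhood $\mathcal V$ of $\gamma$ and
a $C^{3,\alpha}$-neighbourhood $\mathcal U$ of $g_0$ such that every metric
$\gamma'\in\mathcal V$ is induced by a Ricci-flat metric in $\mathcal U$. This
metric is unique in $\mathcal U$ up to diffeomorphisms fixing $\Sigma$ pointwise.
\end{enumerate}
\end{theorem}

The same convexity condition controls the sign of the Brown--York mass
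\cite{BY}. If $M$ is strictly convex, Shi and Tam \cite{ST} proved that
\begin{equation}\label{ST}
\int_\Sigma H\le\int_\Sigma H_0
\end{equation}
for every metric with $R\ge0$ and $H>0$ inducing $\gamma$. Eichmair, Miao and
Wang \cite{EMW} asked whether convexity is necessary. They extended \eqref{ST} to
mean convex hypersurfaces of positive scalar curvature which are star-shaped or,
more generally, can be expanded to a strictly convex hypersurface within that
class. Near the Euclidean metric, much less is needed.

\begin{theorem}\label{mass}
Let $M$ be strictly $(n-1)$-convex and let $n+1<p<\infty$. There is $\ep_0>0$
such that \eqref{ST} holds for every metric $g$ which induces $\gamma$ and
satisfies
$$\|g-g_0\|_{W^{1,p}}<\ep_0,\qquad R\ge0,\qquad H\ge H_0-2\tau .$$
Equality holds if and only if $g$ is trivial.
\end{theorem}

\begin{theorem}\label{sharp}
{\rm(a)} If $T_0$ has a negative eigenvalue at some point, then there are
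scalar-flat metrics which induce $\gamma$, converge smoothly to $g_0$ and violate
\eqref{ST}.

{\rm(b)} For every $n\ge3$ there is a strictly $(n-1)$-convex solid torus
carrying scalar-flat metrics with $H>0$ which induce $\gamma$, converge to $g_0$
in $W^{1,p}$ for every $p<\infty$ and violate \eqref{ST}.
\end{theorem}

\section{Preliminaries on orthonormal frames}

A \emph{frame} for a metric $g$ on $M$ is an $\R^{n+1}$-valued one-form
$\theta=(\theta^a)$ with $g=\theta^a\otimes\theta^a$. Repeated indices $a,b,c$
are summed from $1$ to $n+1$. We use $g$ to identify vectors and one-forms, while
$\la\;,\;\ra$ denotes the Euclidean product. If $(E_a)$ is the dual basis, we put
$$
\Gamma_{abc}=g(\nabla_{E_a}E_b,E_c),\qquad
Q_b=\Gamma_{aba}=\dv E_b,\qquad
\Theta_{abc}=\Gamma_{abc}+\Gamma_{bca}+\Gamma_{cab}.
$$
We regard $\Gamma$ as a $3$-tensor, skew in its last two entries, $Q$ as a
one-form and $\Theta$ as a three-form, with
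$|\Gamma|^2=\Gamma_{abc}\Gamma_{abc}$ and
$|\Theta|^2=\frac16\Theta_{abc}\Theta_{abc}$. One has
\begin{equation}\label{dtheta}
d\theta^a(E_b,E_c)=\Gamma_{bac}-\Gamma_{cab},\qquad
\theta^a\wedge d\theta^a=-2\Theta .
\end{equation}
By the Koszul formula, $\Gamma$ and $d\theta$ determine each other linearly, so
that their norms are comparable. Expanding $|\Theta|^2$ gives
\begin{equation}\label{alg}
\Gamma_{abc}\Gamma_{cab}=|\Theta|^2-\tfrac12|\Gamma|^2 .
\end{equation}
We also need the tensor
$$U_{abc}=\Gamma_{abc}+\delta_{ab}Q_c-\delta_{ac}Q_b ,$$
which is skew in $b,c$. The next two formulae are classical in the frame
formulation of General Relativity, where $U$ is known as a superpotential.

\begin{lemma}
The scalar curvature and the Einstein tensor $G=\Ric-\frac12Rg$ satisfy
\begin{align}
R&=-2\dv Q+|Q|^2+|\Theta|^2-\tfrac12|\Gamma|^2,\label{scal}\\
G_{ab}&=E_c(U_{abc})+O(|\Gamma|^2),\label{einstein}
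\end{align}
where the implied constant depends only on $n$.
\end{lemma}

\begin{proof}
For any vector field $X$,
$$\Ric(X,X)=\dv\big(\nabla_XX-(\dv X)X\big)+(\dv X)^2-\tr(\nabla X\circ\nabla X).$$
Take $X=E_b$ and sum over $b$. Since $\nabla_{E_b}E_b=-Q$ and
$\tr(\nabla E_b\circ\nabla E_b)=-\Gamma_{abc}\Gamma_{cab}$, formula \eqref{scal}
follows from \eqref{alg}. The definition of the curvature tensor gives
$\Ric_{ab}=E_c(\Gamma_{abc})-E_a(Q_b)+O(|\Gamma|^2)$, and \eqref{scal} gives
$R=-2E_c(Q_c)+O(|\Gamma|^2)$. This proves \eqref{einstein}.
\end{proof}

\section{Frames along the boundary hypersurface}

Given a vector field $v$ tangent to $\Sigma$, put $u=\nu_0-v$, so that
$|u|^2=1+|v|^2$. Let $\rho$ be the Euclidean reflection in the hyperplane
$u^\perp$. Suppose that $g$ induces $\gamma$. We say that a frame is
\emph{adapted}, with \emph{tilt} $v$, if along $\Sigma$
$$\theta(X)=\rho X\quad(X\in T\Sigma),\qquad\theta(\nu)=-\rho\nu_0 .$$
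Since $\rho u=-u$, an adapted frame satisfies
\begin{equation}\label{tilt}
\theta(X)-X=\frac{2\la v,X\ra}{|u|^2}\,\theta(\nu+v),\qquad X\in T\Sigma .
\end{equation}
Let $\iota:\Sigma\to M$ be the inclusion.

\begin{lemma}\label{adapted}
Suppose that $g$ induces $\gamma$, that $\theta$ is a frame close to $dx$ along
$\Sigma$, and that $\iota^*(dx^a\wedge\theta^a)=0$. Then $\theta$ is adapted. If
$N=\theta(\nu)$, its tilt is $v=-N^\top/(1+\la N,\nu_0\ra)$, and
$1+|v|^2=2/(1+\la N,\nu_0\ra)$.
\end{lemma}

\begin{proof}
With this choice of $v$, one has $N=-\rho\nu_0$. Both $\theta$ and $\rho$ map
$T\Sigma$ isometrically onto $N^\perp$, so $\theta=\rho\,O$ on $T\Sigma$ for an
orthogonal endomorphism $O$ of $T\Sigma$. The tangential parts therefore satisfy
$\theta^\top=\rho^\top O$. Now $\rho^\top$ is symmetric, $\theta^\top$ is
symmetric by hypothesis, and both are close to the identity. By uniqueness of the
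polar decomposition, $O$ is the identity.
\end{proof}

\begin{lemma}\label{boundary}
A smooth adapted frame satisfies, along $\Sigma$,
\begin{align}
|u|^2Q(\nu)&=|u|^2(H-H_0)+2T_0(v,v)+2\dv_\Sigma v,\label{Qnu}\\
U(\nu+v,v,\nu)&=(T+T_0)(v,v).\label{Unu}
\end{align}
\end{lemma}

\begin{proof}
For all vector fields, $\Gamma(X,Y,Z)=g(\nabla_XY,Z)-\la X(\theta Y),\theta Z\ra$.
Let $X,Y,Z$ be tangent to $\Sigma$ and put
$P(X,Y)=A_0(X,Y)-\la\nabla^\Sigma_Xv,Y\ra$. The derivative $X(u)$ has tangential
part $P(X,\cdot)$ and normal part $A_0(X,v)\nu_0$. Moreover, for $e\in\R^{n+1}$,
$$\rho\,X(\rho)\,e=-\frac2{|u|^2}\big(\la u,e\ra X(u)-\la X(u),e\ra u\big).$$
As $g$ and $g_0$ induce the same connection on $\Sigma$, we obtain
\begin{align*}
\Gamma(X,Y,Z)&=\frac2{|u|^2}\big(P(X,Y)\la v,Z\ra-P(X,Z)\la v,Y\ra\big),\\
\Gamma(X,\nu,Z)&=(A+A_0)(X,Z)-\frac2{|u|^2}\big(P(X,Z)+A_0(X,v)\la v,Z\ra\big).
\end{align*}
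Let $(e_i)$ be an orthonormal basis of $T\Sigma$. Then
$Q(\nu)=\sum_i\Gamma(e_i,\nu,e_i)$, and the second formula gives \eqref{Qnu}.
Setting $S=2|u|^{-2}\big(|v|^2\tr P-P(v,v)\big)$, we also find
\begin{align*}
U(\nu,v,\nu)&=-\sum_i\Gamma(e_i,v,e_i)=S,\\
U(v,v,\nu)&=|v|^2Q(\nu)-\Gamma(v,\nu,v)=(T+T_0)(v,v)-S .
\end{align*}
The sum of these two equalities is \eqref{Unu}.
\end{proof}

\section{Two Reilly formulae for frames}

Integrals over $M$ are taken with respect to $g$. No derivative of the tilt
appears in the two formulae below. This will allow us to apply them to frames of
class $W^{1,p}$.

\begin{proposition}\label{reilly}
Let $\theta$ be a smooth adapted frame with tilt $v$.

If $w$ is a smooth function on $M$ equal to $1+|v|^2$ on $\Sigma$, then
\begin{equation}\label{R1}
\begin{split}
\int_\Sigma(H_0-H)={}&\int_\Sigma\big(2T_0(v,v)+(H-H_0)|v|^2\big)\\
&+\frac12\int_M\Big(w\big(R+\tfrac12|\Gamma|^2-|\Theta|^2\big)-g(wQ+2dw,Q)\Big).
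\end{split}
\end{equation}

If $k=\theta-dx$, then, with a constant $C$ depending only on $n$,
\begin{equation}\label{R2}
\begin{split}
2\int_\Sigma\frac{(T+T_0)(v,v)}{1+|v|^2}
&+\int_M\big(\tfrac12|\Gamma|^2-|\Theta|^2-|Q|^2\big)\\
&\le C\int_M|k|\big(|\Ric|+|\Gamma|^2\big).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
To get \eqref{R1}, multiply \eqref{scal} by $w$, integrate by parts and use
\eqref{Qnu}. The term $\dv_\Sigma v$ has zero integral.

For \eqref{R2}, put $k_{ab}=k^a(E_b)$ and $Z=U_{abc}k_{ab}E_c$. Since
$dk=d\theta$, formula \eqref{dtheta} gives
$$E_c(k_{ab})-E_b(k_{ac})=\Gamma_{cab}-\Gamma_{bac}+O(|k||\Gamma|).$$
As $U$ is skew in $b,c$, it follows from \eqref{einstein} that
$$\dv Z=G_{ab}k_{ab}+U_{abc}\Gamma_{cab}+O(|k||\Gamma|^2),$$
and \eqref{alg} gives
$U_{abc}\Gamma_{cab}=|\Theta|^2-\frac12|\Gamma|^2+|Q|^2$. On the boundary, using
skew-symmetry again, together with \eqref{tilt} and \eqref{Unu}, we have
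$$g(Z,\nu)=\sum_iU\big(\theta^{-1}k(e_i),e_i,\nu\big)
=\frac{2\,U(\nu+v,v,\nu)}{|u|^2}=\frac{2(T+T_0)(v,v)}{1+|v|^2}.$$
The divergence theorem concludes the proof.
\end{proof}

\section{An elliptic gauge with local boundary conditions}

In this section and the next one, $M$ is strictly $(n-1)$-convex. In particular
$H_0=\tr T_0/(n-1)>0$. We fix $n+1<p<\infty$, and $C$ denotes constants depending
only on $M$ and $p$. The operators $\delta$ and $\Delta$ are Euclidean unless
they carry a subscript.

\begin{lemma}\label{hodge}
Let $\beta$ be a form of degree $1$ or $2$ and of class $W^{1,p}$ on $M$. If
$d\beta=0$, $\delta\beta=0$ and $\iota^*\beta=0$, then $\beta=0$. Consequently, a
closed one-form $\beta$ of class $W^{1,p}$ with $\iota^*\beta=0$ is the
differential of a function vanishing on $\Sigma$.
\end{lemma}

\begin{proof}
The form $\beta$ is smooth by elliptic regularity. Put $b=i_{\nu_0}\beta$. The
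Reilly formula for forms \cite{RS}, on a flat domain and for $\iota^*\beta=0$,
reads
$$\int_M\big(|d\beta|^2+|\delta\beta|^2\big)=\int_M|\nabla\beta|^2+\int_\Sigma B,$$
where $B=H_0b^2$ in degree $1$ and $B=T_0(b,b)$ in degree $2$. So $\beta$ is
parallel and vanishes on $\Sigma$, whence $\beta=0$. For the last assertion,
solve $\delta df=\delta\beta$ with $f_{|\Sigma}=0$ and apply the first one to
$\beta-df$.
\end{proof}

\begin{proposition}\label{gauge}
Fix $s\in\{0,1\}$. Let $g$ induce $\gamma$, and suppose that
$\ep=\|g-g_0\|_{W^{1,p}}$ is small enough. Then there are an adapted frame
$\theta$, with tilt $v$, and a function $w$, both of class $W^{1,p}$ and
depending smoothly on $g$, such that
\begin{equation}\label{system}
\left\{
\begin{array}{rll}
wQ+2dw&=0&\quad\text{on }M,\\
d(dx^a\wedge\theta^a)&=0&\quad\text{on }M,\\
w&=1+s|v|^2&\quad\text{on }\Sigma .
\end{array}\right.
\end{equation}
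They satisfy
\begin{equation}\label{small}
\|\theta-dx\|_{W^{1,p}}+\|w-1\|_{W^{1,p}}\le C\ep,\qquad
|\Theta|\le C\ep|\Gamma| .
\end{equation}
Moreover, \eqref{R2} holds for $\theta$, the identity \eqref{scal} holds when
tested against $W^{1,p}_0$, and \eqref{R1} holds if $s=1$.
\end{proposition}

\begin{proof}
Write $\theta^a=\theta_{ab}dx^b$ and regard $\theta$ as a matrix. The map
$\theta\mapsto\big(\theta^t\theta,\frac12(\theta-\theta^t)\big)$ has invertible
differential at the identity $I$. Let $\vartheta$ be its local inverse. Thus, for
a small two-form $\eta$, the matrix $\theta=\vartheta(g,\eta)$ is the frame of
$g$ near $dx$ with $dx^a\wedge\theta^a=2\eta$.

For $x\in\Sigma$, let $N$ be the unit normal to $\theta(T_x\Sigma)$ which is
close to $\nu_0$, and put $W(x,\theta)=2/(1+\la N,\nu_0\ra)$. Using a collar and
a cut-off function, extend $W$ smoothly to all $x\in M$ in such a way that
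$W=1+O(|\theta-I|^2)$. Let $\mathcal Z$ be the space of closed two-forms $\eta$
of class $W^{1,p}$ with $\iota^*\eta=0$. For $\eta\in\mathcal Z$ and
$\zeta\in W^{1,p}_0(M)$, define
$$\theta=\vartheta(g,\eta),\quad w=1+s\big(W(x,\theta)-1\big)+\zeta,\quad
\Psi(g,\eta,\zeta)=wQ+2dw .$$
The form $Q$ is linear in the first derivatives of $\theta$, with coefficients
depending smoothly on $\theta$. Since $W^{1,p}\subset C^0$, the map $\Psi$ is
smooth near $(g_0,0,0)$, for the $W^{1,p}$ topology, with values in the $L^p$
one-forms. It vanishes at that point, where its differential with respect to
$(\eta,\zeta)$ is
$$(\eta,\zeta)\longmapsto\delta\eta+2d\zeta .$$

This operator is injective. Indeed, $\delta\eta$ and $d\zeta$ are
$L^2$-orthogonal, so an element of the kernel has $\zeta=0$ and $\delta\eta=0$,
and then $\eta=0$ by Lemma \ref{hodge}. It is also surjective. In fact, the
problem
$$(d\delta+\delta d)\beta=\sigma,\qquad\iota^*\beta=0,\qquad
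\iota^*\delta\beta=0$$
has a solution $\beta\in W^{2,p}$ for every $L^p$ one-form $\sigma$ orthogonal to
the closed and coclosed one-forms with zero pull-back \cite[Chapter 2]{Sw}. By
Lemma \ref{hodge} there are no such forms, and we may take $\eta=d\beta$ and
$\zeta=\frac12\delta\beta$.

The implicit function theorem now gives a zero of $\Psi$ satisfying the first
estimate in \eqref{small}. By Lemma \ref{adapted}, the frame is adapted and
\eqref{system} holds. The second equation in \eqref{system} says that
$dx^a\wedge d\theta^a=0$. Hence $-2\Theta=(\theta^a-dx^a)\wedge d\theta^a$ by
\eqref{dtheta}, which gives the second estimate.

Finally, approximate $\eta$ in $W^{1,p}$ by smooth forms $\eta_j$ with
$\iota^*\eta_j=0$, not necessarily closed, and approximate $\zeta$ by smooth
functions of compact support. The frames $\vartheta(g,\eta_j)$ are smooth and
adapted, and the corresponding functions $w_j$ equal $1+s|v_j|^2$ on $\Sigma$.
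Frames and functions converge in $W^{1,p}$, and the tilts converge uniformly. So
the three relations in the statement pass to the limit.
\end{proof}

\begin{lemma}\label{trivial}
If the frame of Proposition \ref{gauge} has $\Gamma=0$ and $v=0$, then $g$ is
trivial.
\end{lemma}

\begin{proof}
The frame is parallel, hence smooth and closed, and $\iota^*(\theta-dx)=0$. By
Lemma \ref{hodge}, $\theta=dF$, where $F=x+Y$ and $Y_{|\Sigma}=0$. The extension
of $Y$ by zero has Lipschitz constant at most $C\ep<1$. So $F$ extends to a
homeomorphism of $\R^{n+1}$ fixing the complement of $M$. It follows that $F$ is
a diffeomorphism of $M$, and $g=F^*g_0$.
\end{proof}

\begin{remark}
Gauge conditions for frames which make the gravitational Hamiltonian positive go
back to Nester \cite{Ne} and to Dimakis and M\"uller-Hoissen \cite{DM}. The
technique of prescribing half of the boundary values of a first order elliptic
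system, and of controlling the other half through the boundary term of a Reilly
formula, is used for spinors by Hijazi and Montiel \cite{HM}. Here the free half
is the tilt. The linearization $\delta\eta+2d\zeta$ is the part of lowest degree
of a Dirac equation twisted by the Euclidean spinors, with a boundary condition
of the kind used by Lott \cite{Lo}. The full Dirac equation would involve forms
of higher degree, and with them sums of fewer than $n-1$ principal curvatures.
\end{remark}

\section{The Weyl problem for Ricci-flat metrics}

The rigidity statements in Theorem \ref{weyl} follow from a single estimate.

\begin{proposition}\label{stability}
Let $g$ induce $\gamma$, and suppose that $\ep=\|g-g_0\|_{W^{1,p}}$ is small
enough. Then the frame of Proposition \ref{gauge} with $s=0$ satisfies
\begin{equation}\label{stab}
\frac14\int_M|\Gamma|^2+2\int_\Sigma\frac{(T+T_0)(v,v)}{1+|v|^2}
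\le C\ep\int_M|\Ric| .
\end{equation}
\end{proposition}

\begin{proof}
We have $Q=df$, where $f=-2\log w$ belongs to $W_0^{1,p}$ and $|f|\le C\ep$.
Testing \eqref{scal} against $f$ gives
$$2\int_M|Q|^2=\int_Mf\big(R-|Q|^2-|\Theta|^2+\tfrac12|\Gamma|^2\big)
\le C\ep\int_M\big(|\Ric|+|\Gamma|^2\big).$$
Insert this inequality and \eqref{small} in \eqref{R2}. For small $\ep$, the
terms $C\ep\int_M|\Gamma|^2$ are absorbed by the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
(a) The metrics $g_t=g_0+th$ induce $\gamma$. Their Ricci curvature is $O(t^2)$,
and $T+T_0\ge T_0>0$ for small $t$. By \eqref{stab}, their frames $\theta_t$
satisfy
$$\|d\theta_t\|^2_{L^2(M)}+\|v_t\|^2_{L^2(\Sigma)}=O(|t|^3).$$
The curve $t\mapsto\theta_t$ is smooth in $W^{1,p}$ and starts at $dx$. Its
derivative $\dot\theta$ at $t=0$ is therefore closed, and $\iota^*\dot\theta=0$
by \eqref{tilt}. Lemma \ref{hodge} gives $\dot\theta=dY$ with $Y_{|\Sigma}=0$, so
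that $h=\dot\theta+\dot\theta^t=\Lie_Yg_0$. The second derivatives of $Y$ are
linear combinations of first derivatives of $h$, so $Y$ is smooth.

(b) If $g$ is $C^1$-close to $g_0$, then $T+T_0>0$. Hence \eqref{stab} gives
$\Gamma=0$ and $v=0$, and Lemma \ref{trivial} applies.

(c) We replace the Dirichlet problem by an elliptic one with the same solutions.
For $g\in C^{3,\alpha}$ near $g_0$ and $\gamma'\in C^{4,\alpha}$ near $\gamma$,
put $V=(\Delta_gx^a)\partial_a$ and define $\omega$ on $\Sigma$ by
$ne^{2\omega}=\tr_{\gamma'}(\iota^*g)$. Consider the system
\begin{equation}\label{bvp}
\left\{
\begin{array}{rll}
\Ric+\frac12\Lie_Vg&=0&\quad\text{on }M,\\
V&=0&\quad\text{on }\Sigma,\\
(\iota^*g-e^{2\omega}\gamma')^\circ&=0&\quad\text{on }\Sigma,\\
e^{2\omega}(H^2-|A|^2)-R_{\gamma'}+\omega&=0&\quad\text{on }\Sigma,
\end{array}\right.
\end{equation}
where $^\circ$ denotes the trace-free part with respect to $\gamma$. The
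left-hand sides define a smooth map $\mathcal F(g,\gamma')$ with values in
$C^{1,\alpha}\times C^{2,\alpha}\times C^{3,\alpha}\times C^{2,\alpha}$. By the
Gauss equation, a Ricci-flat metric with $V=0$ and $\iota^*g=\gamma'$ solves
\eqref{bvp}.

Conversely, let $g$ solve \eqref{bvp}. The Bianchi identity gives
$\Delta_gV+\Ric(V)=0$. As $\Ric$ is small and $V_{|\Sigma}=0$, the Poincar\'e
inequality yields $V=0$, and so $\Ric=0$. By the third equation,
$\iota^*g-e^{2\omega}\gamma'$ is a multiple of $\gamma$. Its $\gamma'$-trace is
zero, so $\iota^*g=e^{2\omega}\gamma'$. By the Gauss equation, $H^2-|A|^2$ is the
scalar curvature of this metric, and the last equation becomes
\begin{equation}\label{omega}
\omega=2(n-1)\Delta_{\gamma'}\omega+(n-1)(n-2)|d\omega|_{\gamma'}^2 .
\end{equation}
The maximum principle gives $\omega=0$. Thus $g$ induces $\gamma'$.

Let $L$ be the differential of $\mathcal F$ with respect to $g$ at
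$(g_0,\gamma)$. Up to terms of lower order in the last component,
$$Lh=\Big(-\tfrac12\Delta h,\;\dot V_{|\Sigma},\;(\iota^*h)^\circ,\;
2\la T_0,\dot A\ra\Big),\qquad\dot V=-\dv h+\tfrac12d\tr h .$$
We claim that $L$ is elliptic with parameter. Freeze the coefficients at a
boundary point, with tangential coordinates $y$ and inward normal coordinate $z$,
the latter being labelled by the index $0$. The bounded solutions of
$\Delta h=\lambda h$ with tangential frequency $\xi$ are
$\hat h\,e^{i\xi\cdot y-\mu z}$, where $\mu=(|\xi|^2+\lambda)^{1/2}$. Here
$\lambda\ge0$ and $(\xi,\lambda)\ne0$. The condition $(\iota^*h)^\circ=0$ gives
$\hat h_{jl}=\phi\,\delta_{jl}$ for tangential indices. With
$m=\phi-\frac12\tr\hat h$, the tangential and normal parts of $\dot V=0$ become
$$\mu\hat h_{0j}=i\xi_jm,\qquad\lambda m+(n-1)\mu^2\phi=0 .$$
The principal part of $2\dot A_{jl}$ is
$\partial_jh_{0l}+\partial_lh_{0j}-\partial_0h_{jl}$. So the last boundary
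condition reads $\mu^2\phi\tr T_0=2T_0(\xi,\xi)m$. Combining these equalities, we
get
$$\big(\lambda\tr T_0+2(n-1)T_0(\xi,\xi)\big)m=0 .$$
Since $T_0>0$, this forces $m=0$, then $\phi=0$, and finally $\hat h=0$. The
number of boundary conditions equals the number of components of $h$, so the
claim is proved.

The case $\lambda=0$ shows that $L$ is a Fredholm operator whose kernel consists
of smooth tensors \cite{ADN}. By the theorem of Agranovich and Vishik \cite{AV},
a problem which is elliptic with parameter is uniquely solvable for large
$\lambda$. Replacing $\Delta$ by $\Delta-\lambda$ is a compact perturbation, so
$L$ has index zero.

Suppose now that $Lh=0$. The linearized Bianchi identity gives $\Delta\dot V=0$,
whence $\dot V=0$ and $\Ric'_{g_0}(h)=0$. We have $\iota^*h=2\dot\omega\gamma$,
and the linearized Gauss equation gives
$\dot\omega=2(n-1)\Delta_\gamma\dot\omega$, as in \eqref{omega}. So $\iota^*h=0$.
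By part (a), $h=\Lie_Yg_0$ with $Y_{|\Sigma}=0$. Then $\Delta Y=-\dot V=0$, so
that $Y=0$. Hence $L$ is an isomorphism.

By the implicit function theorem, for each $\gamma'$ near $\gamma$ the system
\eqref{bvp} has exactly one solution $g(\gamma')$ in a fixed
$C^{3,\alpha}$-neighbourhood $\mathcal U_1$ of $g_0$. It depends continuously on
$\gamma'$, and it is smooth when $\gamma'$ is smooth, by elliptic regularity
\cite{ADN}.

It remains to remove the condition $V=0$ from the uniqueness statement. Let $g$
be a Ricci-flat metric inducing $\gamma'$, and solve $\Delta_gF=0$ with
$F_{|\Sigma}=x$. The Schauder estimates bound $\|F-x\|_{C^{4,\alpha}}$ by a
constant times $\|g-g_0\|_{C^{3,\alpha}}$. If $g$ lies in a small enough
neighbourhood $\mathcal U$ of $g_0$, then $F$ is a diffeomorphism of $M$, as in
Lemma \ref{trivial}, and $F_*g\in\mathcal U_1$. This last metric solves
\eqref{bvp}, so it equals $g(\gamma')$. We conclude by choosing $\mathcal V$ so
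small that $g(\gamma')\in\mathcal U$ for all $\gamma'\in\mathcal V$.
\end{proof}

\begin{remark}
The proof of (b) only requires that $g$ be $W^{1,p}$-close to $g_0$ and that
$T+T_0>0$. Inequality \eqref{R2} plays the role of the Herglotz integral formula
for ovaloids, but it involves no support function. This is why $M$ need not be
star-shaped. For $n=2$, a proof of infinitesimal rigidity through the second
variation of the Einstein--Hilbert functional was given by Izmestiev \cite{Iz}.
Deformations which only move the boundary inside a fixed Einstein manifold are
studied in \cite{A3}. Prescribing the conformal class of the boundary together
with one function of $A$, as we do in \eqref{bvp}, is an idea of Anderson
\cite{A1} (see also \cite{W}).
\end{remark}

\section{The total mean curvature near the Euclidean metric}

\begin{proof}[Proof of Theorem \ref{mass}]
Take the frame of Proposition \ref{gauge} with $s=1$. If $\ep_0$ is small, then
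$w\ge\frac12$ and $|\Theta|^2\le\frac14|\Gamma|^2$. So \eqref{R1} and
\eqref{system} give
$$\int_\Sigma(H_0-H)\ge\int_\Sigma\big(2T_0(v,v)+(H-H_0)|v|^2\big)
+\frac14\int_M\big(R+\tfrac14|\Gamma|^2\big).$$
Both integrands on the right are non-negative, the first one because
$H-H_0\ge-2\tau$. This proves \eqref{ST}.

If equality holds, both integrands vanish. Thus $\Gamma=0$, so $Q=0$ and $w$ is
constant. Hence $|v|$ is constant on $\Sigma$. If this constant were not zero, we
would have $H-H_0=-2T_0(v,v)/|v|^2<0$ everywhere, contrary to the equality in
\eqref{ST}. So $v=0$, and $g$ is trivial by Lemma \ref{trivial}. Conversely, a
trivial metric has $H=H_0$.
\end{proof}

To construct counterexamples, we first choose the frame and then take the metric
which it defines. In the next statement, $M$ is an arbitrary domain. Fix a point
$x_0\in\Sigma$, normal coordinates $y$ on $\Sigma$ centred at $x_0$, and a
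function $\psi\in C_c^\infty(\R^n)$. For $0<t\le1$, put
$$\mathcal E_t(\psi)=\int_{\R^n}\Big(T_0(x_0)(\nabla\psi,\nabla\psi)
-\frac t2|\nabla\psi|^2\Delta\psi\Big)dy .$$

\begin{proposition}\label{examples}
For $0<t\le1$ and all small $r>0$, there are scalar-flat metrics $g_{r,t}$
inducing $\gamma$ such that, with $C$ independent of $r$ and $t$,
\begin{equation}\label{gain}
\int_\Sigma(H-H_0)\ge-\tfrac12t^2r^{n+2}\big(\mathcal E_t(\psi)+Cr\big).
\end{equation}
If $r$ is fixed and $t\to0$, then $g_{r,t}\to g_0$ smoothly. If $t$ is fixed and
$r\to0$, then $g_{r,t}\to g_0$ in $W^{1,p}$ for every $p<\infty$, and
$H-H_0+t(\Delta\psi)(y/r)\to0$ uniformly.
\end{proposition}

\begin{proof}
On $\Sigma$, put $f=tr^2\psi(y/r)$ and $v=\frac12\nabla^\Sigma f$, and let $\rho$
be the reflection associated with $v$. For $X\in T\Sigma$, define
$$\sigma(X)=\rho X-X-X(f\nu_0)
=-fA_0X-\frac{2\la v,X\ra}{1+|v|^2}\big(v+|v|^2\nu_0\big).$$
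The derivatives of order $j$ of $f$ and of $\sigma$ are $O(tr^{2-j})$. Let $z$ be
the distance to $\Sigma$, let $\pi$ be the nearest point projection, and let
$\chi$ be a cut-off function equal to $1$ near $0$. Set
$$\theta=dx+d\big(\chi(z/r)\,\pi^*(f\nu_0)\big)+\chi(z/r)\,\pi^*\sigma,
\qquad\bar g=\theta^a\otimes\theta^a .$$
Then $\theta=dx$ outside a set of volume $O(r^{n+1})$, and
$$|\theta-dx|+|d\theta|=O(tr),\qquad|\partial\theta|+|\partial\,d\theta|=O(t).$$
Hence $\Gamma=O(tr)$, and the scalar curvature of $\bar g$ satisfies
$\bar R=O(t)$ by \eqref{scal}. Since $\theta=\rho$ on $T\Sigma$, the metric
$\bar g$ induces $\gamma$ and $\theta$ is adapted, with tilt $v$.

Let $p>n+1$ and $\ell=4n/(n-1)$. As $r\to0$, we have $\bar g\to g_0$ in $W^{1,p}$
and $\bar R\to0$ in $L^p$, uniformly in $t$. So the problem
$$-\ell\Delta_{\bar g}\varphi+\bar R\varphi=0,\qquad\varphi_{|\Sigma}=1$$
has a unique solution, and $\varphi\to1$ in $W^{2,p}\subset C^1$. The metric
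$g_{r,t}=\varphi^{4/(n-1)}\bar g$ is scalar-flat and induces $\gamma$. By
\eqref{Qnu}, its mean curvature is
\begin{equation}\label{Hex}
H=H_0-2\,\frac{T_0(v,v)+\dv_\Sigma v}{1+|v|^2}+Q(\nu)
+\frac\ell2\,\partial_\nu\varphi .
\end{equation}
The convergence statements follow, because
$2\dv_\Sigma v=t(\Delta\psi)(y/r)+O(tr)$.

Using the equation for $\varphi$, then \eqref{scal} multiplied by $\varphi^2$,
and finally $\ell>4$, we find, with respect to $\bar g$,
\begin{align*}
\int_\Sigma\big(2Q(\nu)+\ell\,\partial_\nu\varphi\big)
&=2\int_\Sigma Q(\nu)+\int_M\big(\ell|d\varphi|^2+\bar R\varphi^2\big)\\
&\ge\int_M\big(|2d\varphi+\varphi Q|^2-\tfrac12\varphi^2|\Gamma|^2\big)
\ge-Ct^2r^{n+3}.
\end{align*}
On the other hand, since $\dv_\Sigma v$ has zero integral,
\begin{align*}
2\int_\Sigma\frac{T_0(v,v)+\dv_\Sigma v}{1+|v|^2}
&=2\int_\Sigma\frac{T_0(v,v)-|v|^2\dv_\Sigma v}{1+|v|^2}\\
&=\tfrac12t^2r^{n+2}\big(\mathcal E_t(\psi)+O(r)\big).
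\end{align*}
Integrating \eqref{Hex} now gives \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) Let $T_0(x_0)$ have a negative eigenvalue. Compressing a test function in the
corresponding direction, we find $\psi$ with
$\int T_0(x_0)(\nabla\psi,\nabla\psi)<0$. Then $\mathcal E_t(\psi)$ is bounded
above by a negative constant for all small $t$. Fix $r$ so small that the
right-hand side of \eqref{gain} is positive for these $t$, and let $t\to0$.

(b) Let $M$ be the tube of radius $1$ around a circle of radius $c>1$. The
principal curvatures of $\Sigma$ are $1$, with multiplicity $n-1$, and a function
$\kappa<1$. The minimum of $\kappa$ is $-1/(c-1)$, and we take $x_0$ where it is
attained. The eigenvalues of $T_0$ are $n-1$ and $\tau=n-2+\kappa$, the latter
with multiplicity $n-1\ge2$. Moreover $H_0=1+\tau$. Choose $c$ so that
$\tau_0=\tau(x_0)$ lies in $(0,\frac15)$. Then $M$ is strictly $(n-1)$-convex,
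and there is a number $\Lambda$ with
$$6\tau_0<\Lambda<H_0(x_0).$$

Write $y=(y',y'')\in\R^2\times\R^{n-2}$, where the first factor is contained in
the eigenspace of $\tau_0$. Let $\psi_1$ be the compactly supported radial
function on $\R^2$ with radial derivative $q(\varrho)=\frac12\Lambda\varrho\,
\chi_1(\varrho)$. Here $\chi_1$ is a non-increasing cut-off function equal to $1$
near $0$. Then $\Delta\psi_1=q'+q/\varrho\le\Lambda$. As $\chi_1$ approaches the
characteristic function of $[0,1]$,
\begin{align*}
\int|\nabla\psi_1|^2&=2\pi\int q^2\varrho\,d\varrho
\longrightarrow\frac{\pi\Lambda^2}8,\\
\int|\nabla\psi_1|^2\Delta\psi_1&=\frac{4\pi}3\int q^3d\varrho
\longrightarrow\frac{\pi\Lambda^3}{24}.
\end{align*}
Put $\psi(y)=\psi_1(y')\chi_2(\epsilon y'')$, where
$\chi_2\in C_c^\infty(\R^{n-2})$ and $0\le\chi_2\le1$. As $\epsilon\to0$, we have
$\Delta\psi\le\Lambda+O(\epsilon^2)$ and
$$\epsilon^{n-2}\mathcal E_1(\psi)\longrightarrow
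\tau_0\int\chi_2^2\int|\nabla\psi_1|^2
-\frac12\int\chi_2^3\int|\nabla\psi_1|^2\Delta\psi_1 .$$
If $\chi_2$ is close to the characteristic function of the unit cube and $\chi_1$
is close to that of $[0,1]$, this limit is close to
$\frac1{48}\pi\Lambda^2(6\tau_0-\Lambda)<0$. We have thus found $\psi$ with
$\mathcal E_1(\psi)<0$ and $\max\Delta\psi<H_0(x_0)$. By Proposition
\ref{examples}, for small $r$ the metrics $g_{r,1}$ have $H>0$ and violate
\eqref{ST}.
\end{proof}

The condition $H\ge H_0-2\tau$ in Theorem \ref{mass} is automatic when $\tau>0$
and $g$ is $C^1$-close to $g_0$. Together with Theorem \ref{sharp}, this gives
the following characterization.

\begin{corollary}\label{iff}
Suppose that $\min_\Sigma\tau\ne0$, and let $1\le j\le\infty$. Among the metrics
of non-negative scalar curvature inducing $\gamma$, the Euclidean metric is a
local maximum of $\int_\Sigma H$ for the $C^j$ topology if and only if $M$ is
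strictly $(n-1)$-convex.
\end{corollary}

\begin{remark}
If $H_0>0$ and $\gamma$ has positive scalar curvature, then $|A_0|<H_0$, and so
$T_0>0$. Theorems \ref{weyl} and \ref{mass} therefore apply to every domain
considered in \cite{ST} and \cite{EMW}, and to many others. For instance, the
tube of radius $1$ around a circle of radius $c$ in $\R^4$ is strictly $2$-convex
for $c>2$. It is not simply connected, and for $c<3$ the scalar curvature of its
boundary changes sign. For $2<c<\frac94$, Inequality \eqref{ST} holds near $g_0$
and fails for other mean convex metrics. By contrast, the weaker inequality
$\int_\Sigma H\le\int_\Sigma H_0^2/H$ of \cite{HM} holds for all metrics with
$R\ge0$ and $H>0$ inducing $\gamma$, on any domain.
\end{remark}

\begin{remark}
That $g_0$ is a critical point of the variational problem in Corollary \ref{iff}
was known from \cite{MST}, and a local minimizing property of the ADM mass near
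Euclidean exterior regions was recently proved in \cite{AH}. Our results are also
of a local nature. We do not decide the borderline case $\min_\Sigma\tau=0$. Nor
do we decide whether \eqref{ST} holds far from $g_0$ for every mean convex
boundary of positive scalar curvature.
\end{remark}

\end{document}
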